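\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\X{\mathbb X}
\def\bP{\mathbb P}\def\bE{\mathbb E}
\def\C{\mathcal C}\def\J{\mathcal J}\def\cL{\mathcal L}\def\K{\mathcal K}\def\cG{\mathcal G}
\def\sB{\mathscr B}\def\sS{\mathscr S}\def\sT{\mathscr T}\def\sD{\mathscr D}
\def\1{\mathbf 1}\def\lr{\leftrightarrow}\def\eps{\varepsilon}\def\tilde{\widetilde}

\begin{document}
\title{\bf Large Deviations for Intersections of\\ Critical Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact logarithmic asymptotics of the probability that two independent critical percolation clusters share more than $t$ sites, in high dimension. The speed is $t^{(d-6)/(d-4)}$, and the constant is given by a fourth order variational problem. This disproves a prediction of Asselah and Schapira \cite{AS24}, according to which the speed should be that of branching random walks, $t^{1-4/d}$. Almost all of the intersection lies in one box, where its density tends to zero. The main step is to identify the rate function for the density profile of a single critical cluster.

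\noindent\underline{Keywords and phrases:} Critical Percolation; High Dimension; Intersections; Large Deviations.\\
MSC 2020 \underline{subject classifications:} Primary 60K35, 60F10.
\end{abstract}

\section{Introduction}
\subsection{Overview and results}
Erd\H os and Taylor \cite{ET} showed in 1960 that two independent random walks in dimension five or more have finitely many sites in common. It took sixty years to understand how they manage to have $t$ of them, for $t$ large. Khanin, Mazel, Shlosman and Sina\"i \cite{KMSS} found the exponent $1-2/d$ of the cost. Van den Berg, Bolthausen and den Hollander \cite{BBH} found the constant in a finite time horizon. Asselah and Schapira \cite{AS20} removed the horizon, and proved that the walks meet in a single box, which both fill with a density of order one.

The same question for critical percolation clusters is raised in \cite{AS24}. In high dimension a critical cluster resembles a critical branching random walk, and has the same scaling limit \cite{BRH}. For $d\ge9$, it is proved in \cite{AS24} that two branching random walks share $t$ sites at a cost of order $t^{1-4/d}$, and that two percolation clusters pay at least as much. The exponent $1-4/d$ is predicted there to be sharp for percolation too. We show that it is not, and we compute both the exponent and the constant.

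We consider Bernoulli bond percolation on $\Z^d$, either sufficiently spread-out with $d\ge 9$, or nearest-neighbor with $d$ large enough. Let $\C$ be the cluster of the origin at $p_c$, and $\tilde\C$ an independent copy. The lattice enters our results through two positive constants $D$ and $V$: the critical two-point function is asymptotic to the Green's function of $-D\Delta$, and $\bE[1-e^{-h|\C|}]\sim\sqrt{2h/V}$ as $h\to0$. For a nonnegative function $\rho$ on $\R^d$, set
\begin{equation}\label{def.I}
I(\rho):=\frac1{2V}\int\frac{\big(-D\Delta\rho+\frac V2\rho^2\big)^2}{\rho}.
\end{equation}
Precisely, $I(\rho)=\frac V2\int w^2\rho$ if $\rho$ is in weak $L^3$ and $-D\Delta\rho+\frac V2\rho^2=Vw\rho$ as distributions, with $w\in L^2(\rho)$. For any other Radon measure, $I=\infty$. Finally let $\gamma:=\frac{d-6}{d-4}$, and note that $\gamma>1-\frac4d$.

\begin{theorem}\label{theo.main}
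One has
$$\lim_{t\to\infty}-\frac1{t^{\gamma}}\log\bP\big(|\C\cap\tilde\C|>t\big)=\mathcal I_\infty:=2\inf\Big\{I(\rho):\int\rho^2\ge1\Big\},$$
and this limit is positive and finite.
\end{theorem}

The second result locates the intersection. The relevant box has volume $t^{d/(d-4)}$, so that, in contrast with random walks, the intersection has vanishing density in it. Let $Q(x,r)$ be the cube of center $x$ and side length $r$.

\begin{theorem}\label{theo.scenario}
For any $\eps>0$ there is $L>0$ such that
$$\lim_{t\to\infty}\bP\Big(\exists x\in\Z^d:\ |\C\cap\tilde\C\cap Q(x,Lt^{\frac1{d-4}})|>(1-\eps)t\ \Big|\ |\C\cap\tilde\C|>t\Big)=1.$$
\end{theorem}

Both theorems come from a result on a single cluster, which plays for critical percolation the role that the Donsker--Varadhan theorem plays for random walks. A cluster crossing a box of side $N$ typically has $N^4$ points in it, and all such clusters together have $N^{d-2}$ points \cite{Aiz,KN}. We find the cost for one cluster to be that large. Let $\rho_N:=N^{2-d}\sum_{x\in\C}\delta_{x/N}$, and use the vague topology.

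\begin{theorem}\label{theo.profile}
For any closed set $\mathcal F$ of Radon measures on $\R^d$, and any open increasing set $\mathcal O$,
$$\limsup_{N\to\infty}\frac{\log\bP(\rho_N\in\mathcal F)}{N^{d-6}}\le-\inf_{\mathcal F}I,\qquad
\liminf_{N\to\infty}\frac{\log\bP(\rho_N\in\mathcal O)}{N^{d-6}}\ge-\inf_{\mathcal O}I.$$
\end{theorem}

For smooth $\rho$ with compact support, expanding the square gives
$$I(\rho)=\frac{D^2}{2V}\int\frac{(\Delta\rho)^2}\rho+\frac D2\int|\nabla\rho|^2+\frac V8\int\rho^3.$$
The first term is of the kind met for super-Brownian motion, see Lee \cite{Lee}. The last one is a spatial form of Pittel's tail $e^{-a^3/8}$ for the largest component of the critical random graph \cite{Pit}. The last two terms express that a cluster must avoid itself, and tree-graph inequalities do not see them. They explain the exponent: a density $\varrho$ in a box of side $N$ costs about $\varrho N^{d-4}+\varrho^3N^d$ and produces $t=\varrho^2N^d$ common points, so the best choice is $\varrho=N^{-2}$ and $t=N^{d-4}$.

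We do not treat open sets that are not increasing, nor the uniqueness of the optimal profile. The upper bound $\exp(-ct^\gamma)$, without the constant, uses only the upper bound on the two-point function. It thus holds for the nearest-neighbor model in all dimensions $d\ge11$ \cite{FH}.

\subsection{Proof strategy}
We first show, by a moment method, that the intersection is carried by boundedly many boxes of side $N=t^{1/(d-4)}$. As in \cite{AS20}, the concavity of the speed will eventually reduce them to one.

The heart of the proof is the cost inside these boxes. We view critical percolation as percolation at about $p_c-KN^{-2}$, with $K$ large, followed by a sprinkling. The large subcritical clusters, or blobs, are the vertices of a weighted graph on which the sprinkling percolates. Such a picture is used in \cite{BBN} for typical clusters of the hypercube. We prove that the number of contacts between two sets of blobs depends only on their macroscopic densities, even on events of probability $\exp(-MN^{d-6})$ with $M$ arbitrary. This is an approximation in cut norm, a notion applied to percolation in \cite{BBCR}. It is obtained by exploring each blob through much smaller ones.

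Sellke's construction of epidemics \cite{Sel} then identifies a cluster of profile $\rho$ with the union of the blobs that meet a ghost field of intensity proportional to $\rho$. The deviations of this union are nearly Gaussian for large $K$, and this gives \eqref{def.I}. See \cite{AKLP} for large deviations of inhomogeneous random graphs, where the mean-field structure is part of the definition.

\subsection{Organization}
Section \ref{sec.tools} lists the known results we rely on, and proves some general lemmas. Section \ref{sec.plan} states four propositions. They are proved in Sections \ref{sec.loc}--\ref{sec.ldp}, and the theorems are deduced in Section \ref{sec.theo}.

\section{Notation and main tools}\label{sec.tools}
\subsection{Notation and basic results}
Let $\langle x\rangle=|x|\vee1$, $g(x)=\langle x\rangle^{2-d}$ and $G(x)=\langle x\rangle^{4-d}$, so that $g*g\le CG$ and $G\in\ell^2$. We write $f(A)=\sum_{x\in A}f(x)$. A connection holds \emph{off} $F$ if it uses no vertex of $F$. The critical cluster of $x$ is $\C(x)$, and $\J:=\C\cap\tilde\C$.

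For small $\delta\ge0$, let $\omega^\delta$ be percolation with the parameter $p$ given by $1-p_c=(1-p)e^{-\delta}$. We denote its law by $\bP_\delta$, its two-point function by $\tau_\delta$, its susceptibility by $\chi_\delta$, and the $\delta$-cluster of $x$ by $B(x)$. If $\delta<\delta'$, one obtains $\omega^\delta$ from $\omega^{\delta'}$ by \emph{sprinkling} each edge independently with probability $1-e^{-(\delta'-\delta)}$. We use freely the FKG, BK and tree-graph inequalities, the bounds \cite{AN,BA}
\begin{equation}\label{classic}
\bP(|\C|\ge n)\le Cn^{-1/2},\qquad\chi_\delta\asymp1/\delta,\qquad\bE|B(0)|^k\le C^kk!\,\delta^{1-2k},
\end{equation}
and the bounds \cite{HMS}
\begin{equation}\label{HMS}
\tau_\delta(x)\le Cg(x)e^{-c\sqrt\delta|x|},\qquad\bP(\operatorname{diam}B(0)\ge r)\le Cr^{-2}e^{-c\sqrt\delta r}.
\end{equation}
The exact constants come from the following three known results.
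\begin{itemize}
\item[(A1)] Let $\Gamma_m$ be the Green's function of $-D\Delta+m$ on $\R^d$. Then $\tau_\delta(x)=\Gamma_{1/\chi_\delta}(x)+o(g(x))$, as $|x|\to\infty$ and $\delta\to0$. This is the lace expansion asymptotics of \cite{HHS,Hara}, in the form uniform in $p\le p_c$ given by the deconvolution theorem of \cite{LS}.
\item[(A2)] $\bE[1-e^{-h|\C|}]\sim\sqrt{2h/V}$ as $h\to0$ \cite{HS}.
\item[(A3)] Let $\nu$ be the incipient infinite cluster measure. For any cylinder event $E$, one has $\bP(E\mid0\lr Z\text{ off }F)\to\nu(E)$ as $\operatorname{dist}(0,Z\cup F)\to\infty$, along sets for which the conditioning has positive probability \cite{CCHS}.
\end{itemize}

\subsection{Preliminaries}
We start with two standard devices. The first is used for percolation in \cite{Hut}, and the second is a counting argument in the manner of \cite{Jan}.

\begin{lemma}\label{lem.split}
Let $T$ be a finite tree in the lattice, with at least $n$ marked vertices. The vertices of $T$ can be partitioned into subtrees, called pieces, each having between $n$ and $Cn$ marked vertices.
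\end{lemma}
\begin{proof}
Root the tree, and repeatedly cut off a minimal subtree of descendants having at least $n$ marks. Attach what is left to the last piece.
\end{proof}

\begin{lemma}\label{lem.BK}
Let $(E_i)$ be increasing events, $n\ge1$, and $y\ge4\sum_i\bP(E_i)$. The probability that at least $y$ of them occur, with witnesses each of which shares an edge with at most $n$ of these witnesses (itself included), is at most $2^{-y/2n}$.
\end{lemma}
\begin{proof}
Let $k=\lceil y/2n\rceil$. On this event at least $(y/2)^k$ sequences of $k$ events occur disjointly. By BK the expected number of such sequences is at most $(y/4)^k$.
\end{proof}

Taking as witnesses pieces with between $n$ and $Cn$ vertices, we get for any finite $U$ and $n\ge2$,
\begin{equation}\label{count}
\bP\big(|\{x\in U:|\C(x)|\ge n\}|\ge y\big)\le e^{-cy/n},\qquad\text{if }y\ge C|U|n^{-1/2}.
\end{equation}
Also, if $\phi\ge0$ is an increasing function of sets, then
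\begin{equation}\label{product}
\bE\prod_B\big(1+|B\cap U|\,\phi(B)\big)\le\exp\sum_{x\in U}\bE\,\phi(B(x)),
\end{equation}
where $B$ runs over the $\delta$-clusters. To see this, expand the product as a sum over sets of points of $U$ in distinct clusters, and reveal these clusters one after the other.

The next bound is a form of the $n$-point inequality of \cite{AS24}. For a tree $T$ with vertices in $\Z^d$, write $f[T]=\prod_{\{x,y\}\in T}f(x-y)$.

\begin{lemma}\label{lem.npoint}
If $X\subset\Z^d\setminus\{0\}$ has $k$ points, then $\bP(X\subset\C)\le C^k\sum_TG[T]$, where the sum is over plane trees with vertex set $X\cup\{0\}$ and root $0$.
\end{lemma}
\begin{proof}
One has $\sum_zg(v-z)g(z-x)g(z-y)\le CG(x-y)(g(v-x)+g(v-y))$. Indeed we may assume $|v-y|\ge|x-y|/2$, and use $g(v-z)g(z-x)\le Cg(v-x)(g(v-z)+g(z-x))$. Split a tree-graph diagram joining $v$ to $X$ at its first branch point. By induction, the sum of these diagrams is at most $C^{2k-1}\sum_Tg(v-\mathrm{root}(T))G[T]$, over rooted plane trees on $X$, because such a tree is in a unique way one plane tree grafted as the first child of the root of another. Take $v=0$.
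\end{proof}

There are at most $4^k$ shapes of plane trees with $k$ edges. Summing from the leaves, for any even $f\ge0$,
\begin{equation}\label{treesum}
\sum_Tf[T]\le\Big(4\sup_x\sum_{y\in X}f(x-y)\Big)^k,\qquad\sum_{|X|=k}\sum_Tf[T]\le(4\|f\|_1)^k.
\end{equation}
By H\"older's inequality it follows that for $\frac d{d-4}<q\le2$,
\begin{equation}\label{qsum}
\sum_{|X|=k}\bP(X\subset\C)^q\le(Ck)^k.
\end{equation}
In particular $|\J|$ has moments of all orders.

We now describe the effect of an obstacle on long connections. Given $R\ge1$, let
$$a_F(x):=\nu\big(0\lr\infty\text{ off }(F-x)\cap Q(0,R)\big).$$

\begin{lemma}\label{lem.mix}
For any $R$ and $\zeta>0$ there are $R_1\ge R$ and $\delta_0>0$ such that for $\delta\le\delta_0$, $F\subset Q(0,R)$, and $Z,F'$ at distance at least $R_1$ from $0$,
\begin{align*}
|\bP_\delta(0\lr Z\text{ off }F\cup F')-a_F(0)\,\bP_\delta(0\lr Z\text{ off }F')|&\le\zeta\,\bP_\delta(0\lr Z),\\
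|\bP_\delta(B(0)\cap Q(0,R)=F\mid0\lr Z)-\nu(\C\cap Q(0,R)=F)|&\le\zeta.
\end{align*}
\end{lemma}
\begin{proof}
First, (A3) remains true under $\bP_\delta$ if in addition $\delta\to0$. Indeed, fix a large $n$, and reveal the set $H$ of vertices connected to $Z$ off $F'\cup Q(0,n)$, with the edges touching it. Let $Z'$ be the set of points of $Q(0,n)$ joined to $H$ by an open edge. The conditioning event becomes $\{0\lr Z'\text{ off }F'\cup H\}$. Its probability is bounded below in terms of $n$, unless $Z'=\emptyset$. Replacing $\delta$ by $0$ changes the edges touching the clusters of $Q(0,n)$ with a probability that tends to $0$, uniformly in $H$ and $F'$. So (A3) applies.

Next, for $k$ large, replace the connection to $Z$ off $F$ by a connection to $Q(0,k)^c$ off $F$, and compute $B(0)\cap Q(0,R)$ with the edges of $Q(0,k)$ only. These are cylinder events. On the conditioning event, an error requires a path from $Q(0,R)$ to $Z$ and, disjointly, an arm from $Q(0,R)$ to the boundary of $Q(0,k)$. By BK, FKG and \eqref{classic}, this has probability at most $C_Rk^{-1/2}\bP_\delta(0\lr Z)$.
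\end{proof}

Let $\tau^F_\delta$ be the two-point function off $F$, and $F_{xy}=F\setminus(Q(x,R)\cup Q(y,R))$. Remove $F_{xy}$ by BK, and apply the lemma at $x$ and then at $y$. For any $F$, and $|x-y|\ge CR_1$, we obtain
\begin{equation}\label{twoends}
|\tau^F_\delta(x,y)-a_F(x)a_F(y)\tau_\delta(x-y)|\le2\zeta\tau_\delta(x-y)+\sum_{z\in F_{xy}}\tau_\delta(x-z)\tau_\delta(z-y).
\end{equation}

\begin{lemma}\label{lem.amp}
There is $\alpha>0$ such that $\chi_\delta\sim1/(\alpha\delta)$ and $\bE|B(0)|^2\sim V\chi_\delta^3$, as $\delta\to0$.
\end{lemma}
\begin{proof}
Let $\cG$ be a Poisson ghost field of constant intensity $h$, $B=B(0)$, and $m(\delta,h)=\bP_\delta(0\lr\cG)$. By \eqref{classic}, $|\partial_h^km|\le C_kh^{1/2-k}$. Russo's formula and translation invariance give
$$-\partial_\delta m=\sum_{v\sim0}\bE\big[|B|e^{-h|B|}\,\bP_\delta(v\lr\cG\text{ off }F)|_{F=B}\big].$$
Let $\delta,h\to0$. By Lemma \ref{lem.mix} and BK, the inner probability is $a_B(v)m$, up to an error $o(\sqrt h)+Cm\sum_{z\in B\setminus Q(v,R)}g(z-v)$. Moreover $\bE[|B|e^{-h|B|};z\in B]\le h^{-1}\bP_\delta(0\lr z,0\lr\cG)\le Ch^{-1/2}G(z)$, and $gG$ is summable. So the total error tends to $0$ when $R\to\infty$ afterwards. Lemma \ref{lem.mix} also gives
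$$\bE[(1-e^{-h|B|})a_B(v)]=\nu[a_\C(v)]\,m+o(\sqrt h).$$
This may be differentiated in $h$, since the second derivatives are $O(h^{-3/2})$. Hence $-\partial_\delta m=\alpha m\,\partial_hm+o(1)$, where $\alpha$ is the decreasing limit of $\sum_{v\sim0}\nu[a_\C(v)]$ as $R\to\infty$.

Any limit point $\mu(x,y)$ of $\delta^{-1}m(\delta x,\delta^2y)$ thus solves $\partial_x\mu+\alpha\mu\,\partial_y\mu=0$, with $\mu(0,y)=\sqrt{2y/V}$ by (A2). Following characteristics, $y=\alpha x\mu+\frac V2\mu^2$. By \eqref{classic} the functions $y\mapsto\delta^{-1}m(\delta,\delta^2y)$ have their first three derivatives uniformly bounded on $[0,\infty)$. So $\alpha>0$, and the first two derivatives at $0$ converge, which is the claim.
\end{proof}

\section{Plan of the proof}\label{sec.plan}
From now on $N\to\infty$ and $s:=N^{d-6}$. We fix an arbitrary $M\ge1$, on which constants may depend. An event is \emph{likely} if its complement has probability at most $e^{-Ms+o(s)}$. The first step says that the intersection cannot be spread out.

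\begin{proposition}\label{prop.loc}
For any $\eta\in(0,1]$ there is $\beta>0$ such that the following is likely: every subset of $\J$ with at least $\eta N^{d-4}$ points has more than $\beta N^{d-4}$ points in some cube of side $N$. Moreover $\bP(|\J|>t)\le\exp(-ct^\gamma)$ for $t$ large.
\end{proposition}

We must therefore deal with several boxes at once. Fix $J\ge1$ and centers $z_1,\dots,z_J$ depending on $N$, with $|z_i-z_j|/N\to\infty$ for $i\ne j$. A \emph{window} is a set $W=\bigcup_jQ(z_j,LN)$ with $L$ fixed. Let $\X$ be the disjoint union of $J$ copies of $\R^d$. For a function $\psi=(\psi^j)$ on $\X$ with compact support, let $\psi_N(x)=\sum_j\psi^j((x-z_j)/N)$. The \emph{profile} of a set $S$ is the measure on $\X$ given by $\rho^S(\psi)=N^{2-d}\psi_N(S)$. We extend $I$ to $\X$ by summing over the copies. For a kernel $\pi$ on $\R^d$, let $\pi^N(x)=N^{-d}\pi(x/N)$.

Given $K\ge0$, let $\delta=KN^{-2}$, and call the $\delta$-clusters \emph{blobs}. For distinct blobs, $\kappa(B,B')$ is $\delta$ times the number of lattice edges between them, and $\kappa(B,B)=0$. We extend $\kappa$ additively to sets of blobs. For such a set $\sS$, $|\sS|$ is the number of blobs, and $\1_\sS$ is the indicator of their union. The second step replaces intersections and contacts by functions of the profiles.

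\begin{proposition}\label{prop.hom}
Fix $K\ge0$, $\eps>0$ and a window $W$. Let $\sB$ be the set of blobs with at least $\eps N^4$ points in $W$. There are continuous even kernels $\pi_\theta\ge0$, supported in the ball of radius $\sqrt\theta$, with integral at most $1$ and tending to $1$ as $\theta\to0$, such that for any $\eta>0$ and all $\theta$ small enough the following holds.

(i) Let $U\subset W\cap\bigcup_{B\in\tilde\sB}B$ be a function of the independent configuration $\tilde\omega$. It is likely that
$$\sum_{B\in\sB}\big||B\cap U|-\langle\1_B,\pi^N_\theta*\1_U\rangle\big|\le\eta N^{d-4}.$$

(ii) It is likely that for all $\sS,\sT\subset\sB$, such that the blobs of $\sT$ lie in $W$ and have at most $N^4$ points,
$$\big|\kappa(\sS,\sT)-\alpha\delta\langle\1_\sS,\pi^N_\theta*\1_\sT\rangle\big|\le\eta s.$$
\end{proposition}

The last two steps give the cost of a profile. Let $\C^*=\bigcup_j\C(z_j)$.

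\begin{proposition}\label{prop.upper}
The profile of $\C^*$ is exponentially tight at speed $s$. If $I(\rho)>m>0$, then $\rho$ has a neighborhood $\mathcal O$ such that $\bP(\rho^{\C^*}\in\mathcal O)\le e^{-ms}$ for $N$ large.
\end{proposition}

\begin{proposition}\label{prop.lower}
Let $J=1$ and $z_1=0$. For any $\rho$ and any neighborhood $\mathcal O$ of $\rho$, the probability that $\rho^\C$ dominates an element of $\mathcal O$ is at least $\exp(-I(\rho)s-o(s))$.
\end{proposition}

\section{Proof of Proposition \ref{prop.loc}}\label{sec.loc}
This section uses only $d\ge9$ and $\tau_0\le Cg$.

\subsection{Intersections in a fixed set}
\begin{lemma}\label{lem.cycles}
Let $\Lambda$ be finite, and let $z\in(0,1)$ satisfy $2ez\sup_x\tau_0(\Lambda-x)\le1$. Then for all $u>0$,
$$\bP(|\J\cap\Lambda|\ge u)\le C\exp(-czu+Cz^4|\Lambda|).$$
\end{lemma}
\begin{proof}
We may assume $zu\ge24$. Mark the points of $\Lambda$ independently with probability $z$. Given the event, with probability at least $1/2$ the number $n$ of marked points of $\J$ is at least $zu/2$. Split spanning trees of $\C$ and $\tilde\C$ into pieces having between $12$ and $C$ of these points. View each point as an edge between its two pieces. This gives a bipartite multigraph with bounded degrees, $n$ edges and at most $n/6$ vertices.

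Call \emph{pattern} either four parallel edges, or a cycle of length at least four. As long as there is a pattern, select one and delete its vertices. At the end we have a forest with multiplicities at most three, hence with at most $n/2$ edges. So the selected patterns contain at least $cn$ edges.

A pattern of the first kind is a set of four marked points, connected in both configurations. One of the second kind is a cyclic sequence of $2j\ge4$ marked points, consecutive ones being connected alternately in $\omega$ and in $\tilde\omega$. The selected patterns occur disjointly. Give weight $e^k$ to a pattern with $k$ points. By BK, the expected sum over disjointly occurring families of the product of the weights is at most
$$\exp\Big((ez)^4|\Lambda|\,\bE|\J|^3+\sum_{j\ge2}(ez)^{2j}\operatorname{Tr}\tau_\Lambda^{2j}\Big),$$
where $\tau_\Lambda$ is the matrix $(\tau_0(x-y))_{x,y\in\Lambda}$. Now $ez\|\tau_\Lambda\|\le1/2$ and $\operatorname{Tr}\tau_\Lambda^4\le C|\Lambda|\,\|G\|_2^2$. Markov's inequality concludes the proof.
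\end{proof}

\subsection{Sparse and dense parts}
Suppose that $\J'\subset\J$ has $u=\lceil\eta N^{d-4}\rceil$ points, and at most $\beta N^{d-4}$ in each cube of side $N$. Tile $\Z^d$ by cells of side $\lceil N^{7/d}\rceil$. Call a cell \emph{dense} if it contains more than $\lambda N^3$ points of $\J'$, where $\lambda$ is a small constant.

\emph{Case 1: half of $\J'$ lies in cells that are not dense.} List these points cell by cell, omitting $0$. Cut the list into $k$ blocks of length $b=\lfloor N^2/A\rfloor$, with $A=3M/\eta$ and $Ms\le k\le As$. Choosing one point in each block gives $b^k$ subsets $X$ of $\J$, with $k$ points and at most $2\lambda AN$ in each cell. Let $N_1=\lambda^{-1/d}N$ and $f=\min(G,N^{-4})+N_1^{4-d}$. For any such $X$ and any $x$,
$$\sum_{y\in X}f(x-y)\le C\big(\lambda AN^{-3}+\lambda AN^{-6}N_1^4+kN_1^{4-d}\big)\le CA\lambda^{1-4/d}N^{-2}.$$
Also $\|G^2/f\|_1\le CN_1^4$, since $d>8$. By Lemma \ref{lem.npoint} and Cauchy--Schwarz,
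$$\bP(X\subset\C)^2\le C^k\sum_Tf[T]\cdot\sum_T(G^2/f)[T].$$
Summing over $X$ with \eqref{treesum} and dividing by $b^k$, Case 1 has probability at most $(CA^2\lambda^{1-8/d})^k$. We fix $\lambda$ so that this is at most $e^{-k}$.

\emph{Case 2: half of $\J'$ lies in the union $\Lambda$ of the dense cells.} There are $O(s/N)$ dense cells. One has $|\Lambda|\le CN^d/\lambda$, and $|\Lambda\cap Q|\le C\beta N^d/\lambda$ for each cube $Q$ of side $N$. Hence $N^{-2}\sup_xg(\Lambda-x)$ tends to $0$ with $\beta$. For any $A'$, and $\beta$ small, Lemma \ref{lem.cycles} applies with $z=A'N^{-2}$. It gives $\bP(|\J\cap\Lambda|\ge u/2)\le e^{-cA'\eta s}$ for each fixed $\Lambda$ of this kind.

To sum over $\Lambda$ we argue as in \cite{AS20}. The set $\Lambda$ is determined by a subset $Y$ of $\J$ with one point per dense cell. Fix $q\in(\frac d{d-4},2)$. By H\"older's inequality and \eqref{qsum}, Case 2 has probability at most
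$$\sum_{|Y|=O(s/N)}\bP(Y\subset\C)^q\,e^{-(1-q/2)cA'\eta s}\le e^{-Ms},$$
if $A'$ is large. This proves the first assertion.

For the second one take $\eta=M=1$. It remains to bound the probability that some cube of side $N$ contains $\beta N^{d-4}$ points of $\J$. Lemma \ref{lem.cycles} with $z=cN^{-2}$, and the same summation with $|Y|=1$, give the bound $e^{-c\beta s}$. \qed

\section{Proof of Proposition \ref{prop.hom}}\label{sec.hom}
In this section constants may depend on $K$, $\eps$ and the windows, but not on $\theta$. We set
$$\cL:=\{x:|\C(x)|\ge\eps N^4\},\qquad\delta':=(\theta N)^{-2},\qquad\tau':=\tau_{\delta'}.$$
By \eqref{count} it is likely that $|\cL\cap W|\le CN^{d-2}$, and then $|\sB|\le Cs$. The kernel $\pi_\theta$ is $\alpha(\theta^{-2}-K)\Gamma_{\alpha\theta^{-2}}$, multiplied by a continuous radial cutoff which equals $1$ for $2\theta^2\le|x|\le\sqrt\theta/2$ and vanishes unless $\theta^2\le|x|\le\sqrt\theta$.

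\subsection{Multi-scale regularity of large clusters}
For $U\subset\Z^d$ let $u_r(x)=r^{-d}|U\cap Q(x,r)|$. We say that $U$ is \emph{$A$-regular} if for every cube $Q$ of side $N$ within distance $N^2$ of the centers, and every $1\le r\le N$,
\begin{equation}\label{reg}
\sum_{x\in Q}u_r(x)^3\le AN^{d-2}r^{-4}\big(r^{-1/4}+(r/N)^{3/2}\big)^2.
\end{equation}
Then $|U\cap Q|\le CN^{d-2}$. Up to a change of $A$, regularity is preserved by finite unions and by taking neighbors. By \eqref{HMS}, points farther than $N^2/2$ from the centers will contribute $O(e^{-cN})$ to all sums below, and we ignore them.

One has $\tau'*\1_U\le C\sum_rr^2e^{-cr/\theta N}u_r$, with $r$ dyadic, and $\sum_{x\in U\cap Q}u_r(x)^2\le C\sum_{x\in3Q}u_{2r}(x)^3$. Write $\tau'_{a,b}(x)=\tau'(x)\1\{a\le\langle x\rangle\le b\}$. For $U$ regular and $N$ large, the triangle inequality gives
\begin{align}
\|\tau'*\1_U\|_{\ell^3(Q)}&\le C\theta^{5/3}N^{d/3},\label{R1}\\
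\|\tau'_{a,b}*\1_U\|_{\ell^2(U\cap Q)}&\le CN^{(d-2)/2}\big(a^{-1/4}+\min(\theta,b/N)^{3/2}\big).\label{R2}
\end{align}
If $U$ is contained in a window, \eqref{R1} also holds on the whole of $\Z^d$, by the exponential decay of $\tau'$, and likewise $\|\tau'*\1_U\|_2\le C\theta^{5/3}N^{d/2}$.

The next lemma is the counterpart of the folding estimate used in \cite{AS20}, and is in the spirit of the regularity theorem of \cite{KN}.

\begin{lemma}\label{lem.reg}
For some $A$, it is likely that $\cL$ is $A$-regular.
\end{lemma}
\begin{proof}
It suffices to treat one cube $Q$ and one dyadic $r$. Taking $n$ of order $\varrho^{-2}$ in \eqref{count}, we have for any finite $U$,
\begin{equation}\label{cubic}
\bP(|\cL\cap U|\ge\varrho|U|)\le\exp(-c\varrho^3|U|),\qquad CN^{-2}\le\varrho\le1.
\end{equation}
Work on the likely event $|\cL\cap9Q|\le CN^{d-2}$. Each lattice component of $\cL\cap9Q$ that meets $7Q$ has at least $cN$ points. By touring these components one after the other, we see that $\cL\cap7Q$ lies on a path of length $CN^{d-2}$. Counting increments along it, all the $j$-point subsets of $\cL\cap7Q$ belong to a deterministic family of at most $(CN^{d-2}/j)^{dj}$ sets.

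Cover $5Q$ by disjoint cells of side $r$. Let $\varrho_r=A'(r^{-9/4}+N^{-2})$, with $A'$ large. For dyadic $\varrho\in[\varrho_r,1]$, let $j_\varrho$ be the number of cells in which $\cL$ has density at least $\varrho$. By \eqref{cubic}, the probability that $j_\varrho\ge j$ is at most
$$\exp\big(-c\varrho^3r^dj+dj\log(CN^{d-2}/j)\big).$$
Since $\varrho^3r^d\ge A'^3r^2$, the first term dominates when $j\ge N^{d-2}r^{-2d}$. So it is likely that for all these $\varrho$,
$$j_\varrho\le N^{d-2}r^{-2d}+A's\,\varrho^{-3}r^{-d}.$$
Then at most $C\log(2N/r)$ values of $\varrho$ have $j_\varrho\ge1$. This is clear if $r<\sqrt N$, and otherwise $j_\varrho\ge1$ forces $\varrho^3r^d\le2A's$. Adding the cells of density less than $2\varrho_r$, the left side of \eqref{reg} is at most
$$C\big(\varrho_r^2N^{d-2}+N^{d-2}r^{-d}+s\log(2N/r)\big),$$
which is enough.
\end{proof}

We also need to know that near most of its points, $\cL$ consists of a single $\delta'$-cluster.

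\begin{lemma}\label{lem.strand}
Fix $\theta,R,\eta>0$ and a window. It is likely that the window contains at most $\eta N^{d-2}$ pairs $x,y\in\cL$ with $|x-y|\le R$ that lie in distinct $\delta'$-clusters. This holds uniformly for percolation off any deterministic set.
\end{lemma}
\begin{proof}
Split spanning trees of the clusters forming $\cL$ into pieces of size between $N^3$ and $CN^3$. If $x$ and $y$ are in distinct pieces, they lie in disjoint open trees of size $N^3$. This has probability at most $CN^{-3}$. If they are in the same piece, there are a sprinkled edge $uv$ and disjoint open trees, joining $x$ to $u$ and $y$ to $v$, one of which has size at least $N^3/2$. This has probability at most
$$C\delta'\sum_{u\sim v}\min\big(g(x-u)g(y-v),N^{-3/2}\big)=o(N^{-2}).$$
Apply Lemma \ref{lem.BK} to the union of these two increasing events, with the pieces as witnesses and $n=C_RN^3$. The resulting bound is $\exp(-cN^{d-5})$.
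\end{proof}

\subsection{Exploring a blob by smaller ones}
For a set $B$, let $\sigma_B(v)=a_B(v)\,|\{u\in B:u\sim v\}|$. Recall that this depends on $R$. Let $\sB_S$ be the analogue of $\sB$ for percolation off $S$.

\begin{lemma}\label{lem.main}
Fix $A,\eta>0$ and a window $W'$. For $\theta$ small enough, and then $R$ large enough, the following is likely, uniformly over deterministic $A$-regular sets $S$ and $U\subset W'$, and functions $h$ with $|h|\le N^{-2}\1_U$:
$$\sum_{B\in\sB_S}\big|\alpha h(B)-\langle\sigma_B,\pi^N_\theta*(a_Sh)\rangle\big|\le\eta s.$$
\end{lemma}
\begin{proof}
All clusters, and $\cL$, are taken off $S$. Let $U^*$ consist of the points of $\cL\cup S\cup U$ and their neighbors. It is likely that $U^*$ is regular. We prove the bound with $C\eta$ in place of $\eta$.

Given a forbidden set containing $S$, we explore the blob of a root $y$ as follows. At any time $F$ denotes the union of the forbidden set and of the points found so far. The first step reveals the $\delta'$-cluster of $y$ off $F$. Each later step examines a new edge from a point $u$ of the blob to a point $v\notin F$. With probability $q=1-e^{-(\delta'-\delta)}$ this edge is sprinkled, and we then reveal the $\delta'$-cluster of $v$ off $F$. Let $H$ be the set revealed at a given step, possibly empty. The blobs of $\sB_S$ will be explored in a uniform random order, each from a uniform root in $B\cap W$, the earlier ones being forbidden.

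\emph{Step 1: truncation.} Let $\zeta>0$ be small, and $\bar h(H)=h(H)\1\{|H\cap U|\le\zeta N^2\}$. Let $\varphi=N^{-4}\tau'*(\tau'*\1_U)^2$. By the tree-graph inequality, the $\delta'$-cluster $H$ of $v$, off any set, satisfies $N^{-4}\bE|H\cap U|^2\le\varphi(v)$. Consider the points of $U$ whose $\delta'$-cluster has more than $\zeta N^2$ points in $U$. By \eqref{R1} their expected number is at most $\zeta^{-2}\varphi(U)\le C\zeta^{-2}\theta^5N^{d-4}$. By Lemmas \ref{lem.split} and \ref{lem.BK}, for $\theta$ small, their number exceeds $\eta N^{d-4}$ with probability at most $e^{-c\eta s/\zeta}$. So it is likely that replacing $h$ by $\bar h$ makes a total error at most $\eta s$.

\emph{Step 2: the martingale.} Let $X(B)$ be the sum over the steps of $\bar h(H)-\bE[\bar h(H)\mid\text{past}]$, and $Y(B)$ the sum of $\bE[\bar h(H)^2\mid\text{past}]$. Here conditional expectations are those of the exploration with a fixed root and forbidden set. Let $\lambda=1/(4\zeta)$ and $Z_\pm=\exp(\pm\lambda X-2\lambda^2Y)$. The increments of $2\lambda X$ are bounded by $1$, so $\bE Z_\pm^2\le1$. By Jensen's inequality, $\bE Z_\pm\ge1-2\lambda^2\bE Y$. Thus $\bE(Z_\pm-1)^2\le4\lambda^2\bE Y$. Since $Z\le2+(Z-1)^2$, for a root $y$ and any forbidden set,
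$$\bE[Z_++Z_-;\ |B|\ge\eps N^4]\le CN^{-2}+C\lambda^2\big(\varphi(y)+q\,g*\varphi(y)\big).$$
As $\|\varphi\|_1\le C\theta^{2+10/3}N^{d-2}$, the sum of the right side over $y\in W$ is at most $CN^{d-2}$, with $C$ independent of $\lambda$, once $\theta$ is small. Summing over the number of blobs and over their roots,
$$\bE\exp\sum_{B\in\sB_S}\big(\lambda|X(B)|-2\lambda^2Y(B)\big)\le\sum_{j\ge0}\frac1{j!}\Big(\frac{CN^{d-2}}{\eps N^4}\Big)^j\le e^{Cs}.$$
The first step of a blob has $\bE|h|(H)\le CN^{-2}|U|^{2/d}=o(1)$. So first steps contribute $o(s)$ to the conditional means and to $\sum Y(B)$. By H\"older's inequality and \eqref{R1}, the other steps contribute to $\sum Y(B)$ at most
$$Cq\,\varphi(U^*)=CqN^{-4}\langle\tau'*\1_{U^*},(\tau'*\1_U)^2\rangle\le C\theta^3s.$$
It is thus likely that $\sum|X(B)|\le C(\zeta+\theta^3/\zeta)s$. Replacing $\bar h$ by $h$ in the conditional means costs at most $Cq\varphi(U^*)/\zeta$. For $\zeta$ and then $\theta$ small, it is therefore likely that
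\begin{equation}\label{comp}
\sum_{B\in\sB_S}\Big|h(B)-q\sum_{(u,v)}\sum_y\tau^F_{\delta'}(v,y)h(y)\Big|\le C\eta s,
\end{equation}
where $(u,v)$ runs over the edges examined for $B$, and $F\subset S\cup\cL$ is the current set.

\emph{Step 3: the conditional means.} The terms with $|v-y|\ge\sqrt\theta N/2$ sum to at most $C\theta^{-C}e^{-c/\sqrt\theta}s$, and we discard them. So $u$ lies in a fixed window. Take $R_1$ from Lemma \ref{lem.mix}, for $R$ and a precision $\zeta'$. Call $u$ \emph{good} if within distance $CR_1$ of it there is no point of $S\cup U$, and every point of $\cL$ is in the $\delta'$-cluster of $u$. Call $y\in U$ \emph{good} if there is no point of $\cL$ within distance $CR_1$ of it.

Apply Lemma \ref{lem.strand}, and apply \eqref{count} with a large constant $n$ to the neighborhood of $S\cup U$ in the window. For any $\eta'>0$, it is likely that at most $\eta'N^{d-2}$ points are not good. By \eqref{R2} and Cauchy--Schwarz, the terms involving them sum to at most $C\theta^{-2}\sqrt{\eta'}s$. The same two estimates apply to $\sum_B\langle\sigma_B,\pi^N_\theta*(a_Sh)\rangle$, since $\pi^N_\theta\le Cq\tau'$ by (A1).

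For good $u$, the examined edges are exactly those with $v\notin B$, and $a_F(v)=a_B(v)$. For good $y$ one has $a_F(y)=a_S(y)$. By \eqref{twoends} and \eqref{R2}, replacing $\tau^F_{\delta'}(v,y)$ by $a_B(v)a_S(y)\tau'(v-y)$ costs at most
$$CqN^{-2}\Big(\zeta'\langle\1_{U^*},\tau'*\1_U\rangle+\sum_{z\in U^*}\big(\tau'_{R/2,\infty}*\1_{U^*}\big)(z)\,\big(\tau'_{R/2,\infty}*\1_U\big)(z)\Big)\le C\theta^{-2}\big(\zeta'+R^{-1/2}+\theta^3\big)s.$$
Finally we replace $\alpha q\tau'$ by $\pi^N_\theta$. By (A1) and Lemma \ref{lem.amp} they differ by $o(N^{-d})$ for $2\theta^2N\le|v-y|\le\sqrt\theta N/2$. By \eqref{R2}, the pairs with $R\le|v-y|\le2\theta^2N$ contribute at most $C\theta^{-2}(R^{-1/4}+\theta^3)s$. All errors are below $\eta s$ if we choose $\theta$, then $R$, then $\zeta'$ and $\eta'$.
\end{proof}

\subsection{Conclusion}
We first compare $\sigma_B$ with $\1_B$. Let $\psi\in C_c(\X)$ with $|\psi|\le1$. The cosets $U$ of $\lceil N^{2/d}\rceil\Z^d$ are regular, and there are $(1+o(1))N^2$ of them. Apply Lemma \ref{lem.main} with $S=\emptyset$ and $h=N^{-2}\psi_N\1_U$, and sum over the cosets. Since $\pi_\theta*\psi\to\psi$ uniformly, we find that for any $\eta>0$ and all $R$ large, it is likely that
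\begin{equation}\label{sigma}
\sum_{B\in\sB}|\langle\sigma_B-\alpha\1_B,\psi_N\rangle|\le\eta N^{d-2}.
\end{equation}
By taking a finite net, this holds simultaneously for all $\psi$ in a bounded equicontinuous family with a common compact support. For fixed $\theta$, the functions $N^4\pi^N_\theta*(a_Sh)$ come from such a family. So in Lemma \ref{lem.main} we may replace $\sigma_B$ by $\alpha\1_B$, for blobs of $\sB$. Taking $S=\emptyset$ and $h=N^{-2}\1_U$ proves (i), because $U$ is likely to be regular by Lemma \ref{lem.reg}.

For (ii), assume first that $\sS$ and $\sT$ are disjoint. Let $S$ be the union of the blobs of $\sS$. Given that these sets are blobs, the other blobs are those of percolation off $S$. Let $W'$ be a window containing the $2N$-neighborhood of $W$. For $v\in W'\setminus S$, let $h(v)$ be $N^{-2}$ times the number of neighbors of $v$ in $S$, and let $h=0$ elsewhere. Then $\kappa(B,\sS)=Kh(B)$ for $B\in\sT$, and $a_Sh=N^{-2}\sigma_S$ on $W'$.

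By \eqref{product}, $\bE\,2^{|\sB|}\le e^{Cs}$. Applying Lemma \ref{lem.main} to a multiple of $h$, with $M+C$ in place of $M$, it is likely that its conclusion holds for all $\sS$ with $S$ regular, hence for all $\sS$. By Lemma \ref{lem.strand}, $\sigma_S$ and $\sum_{B\in\sS}\sigma_B$ differ in $\ell^1(W')$ by an arbitrarily small multiple of $N^{d-2}$. Using \eqref{sigma} once for $\sT$ and once for $\sS$ gives (ii) in this case.

In general, color the blobs red or blue at random. Apply the disjoint case to the red blobs of $\sS$ and the blue blobs of $\sT$, and average. Only the diagonal terms $\alpha\delta\langle\1_B,\pi^N_\theta*\1_B\rangle$, for $B\in\sS\cap\sT$, are missing. They sum to $o(s)$, since $|B|\le N^4$. \qed

\section{Proof of Propositions \ref{prop.upper} and \ref{prop.lower}}\label{sec.ldp}
\subsection{Thresholds and ghost fields}
Here $K$ is large, and constants do not depend on it unless we say so.

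Given $\omega^\delta$, critical clusters are obtained by joining each pair of blobs independently with probability $1-e^{-\kappa(B,B')}$. We grow them from some initial blobs, treating the blobs found one at a time. When $B'$ is treated, it finds each new blob $B$ with this probability, and becomes its parent. Following Sellke \cite{Sel}, give the blobs independent mean one exponential thresholds $\xi_B$. By lack of memory, one may equivalently declare $B$ found when the sum of $\kappa(B,B')$ over the treated blobs $B'$ reaches $\xi_B$. One may also use thresholds for some of the pairs $(B',B)$ only, and independent coins for the others.

For a function $\psi$ on $\X$ let $\hat\psi=\alpha KN^{-4}\psi_N$. Let $P_K=\alpha K(\alpha K-D\Delta)^{-1}$. This is the convolution with a probability density of range $K^{-1/2}$, and
\begin{equation}\label{PK}
P_K\psi=\psi+\frac D{\alpha K}P_K\Delta\psi.
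\end{equation}
Let $\psi,\psi'$ be Lipschitz with compact support. For $x$ in a window, let $\bar x$ be the corresponding point of $\X$. Uniformly in $x$, as $N\to\infty$,
\begin{align}
N^2\,\bE\,\hat\psi(B(x))&=P_K\psi(\bar x)+o(1),\label{mom1}\\
N^2\,\bE\big[\hat\psi(B(x))\hat\psi'(B(x))\big]&=\frac V{\alpha K}\psi(\bar x)\psi'(\bar x)+O(K^{-3/2})+o(1).\label{mom2}
\end{align}
The first line follows from (A1), \eqref{HMS} and Lemma \ref{lem.amp}. The second follows from Lemma \ref{lem.amp} and the tree-graph bound $\bE[|B(x)|\sum_{y\in B(x)}|y-x|]\le C\delta^{-7/2}$.

Call a blob \emph{oversized} if it has more than $K^{-3/2}N^4$ points, or diameter more than $N$. By \eqref{classic}, \eqref{HMS} and Cauchy--Schwarz,
\begin{equation}\label{over}
\bE\big[e^{c\delta^2|B(x)|};\ B(x)\text{ oversized}\big]\le C\delta e^{-c\sqrt K}.
\end{equation}
Use \eqref{product} with $\phi(B)=c\delta^2e^{c\delta^2|B|}\1\{B\text{ oversized}\}$. It shows that oversized blobs are likely to cover at most $CK^{-2}N^{d-2}$ points of a given window.

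For $h\ge0$, let $\K_h$ be the union of the blobs with $\xi_B\le h(B)$. It has the law of the union of the blobs that meet a Poisson ghost field of intensity $h$.

\begin{lemma}\label{lem.ghost}
Let $h\ge0$ and $b$ have finite support. Set $\bar b=|b|+(\tau_\delta*|b|)(\tau_\delta*h)$ and $\mathcal E(y)=e^y-1-y$. Then
$$\log\bE\,e^{b(\K_h)}\le\bE\,b(\K_h)+\sum_xh(x)\,\bE\,\mathcal E\big(\bar b(B(x))\big).$$
\end{lemma}
\begin{proof}
Let the ghosts arrive during the time interval $[0,1]$, reveal their blobs, and consider the Doob martingale of $b(\K_h)$. When a blob $B$ is revealed, it jumps by $b(B)$, plus the effect of deleting $B$ on the expected contribution of the future ghosts. By BK, the probability that $y$ is connected to a ghost through $z$ is at most $\tau_\delta(y-z)\,\tau_\delta*h(z)$. So the jump is at most $\bar b(B)$ in absolute value. Now $\mathcal E(y)\le\mathcal E(|y|)$, and the blob of a new ghost at $x$ is dominated by $B(x)$. The result follows from the exponential supermartingale.
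\end{proof}

\subsection{Proof of Proposition \ref{prop.upper}}
Let $\mathcal U\subset\X$ be a finite union of open cubes, and $y>0$. Use \eqref{count} with $n$ of order $|\mathcal U|^2N^4/y^2$. At most $Jn$ points of $\C^*$ are in clusters smaller than $n$. So for $N$ large,
$$\bP(\rho^{\C^*}(\mathcal U)>y)\le\exp(-cy^3s/|\mathcal U|^2).$$
The choice $n=N^4$ gives the bound $e^{-cys}$ for all $y\ge C(|\mathcal U|+1)$, uniformly over large cubes. This yields exponential tightness.

Suppose now that $\bP(\rho^{\C^*}\in\mathcal O)\ge e^{-ms}$ for every neighborhood $\mathcal O$ of $\rho$ and arbitrarily large $N$. We must show that $I(\rho)\le m$. The last display gives $\rho(\mathcal U)\le C|\mathcal U|^{2/3}$, so $\rho$ is a function in weak $L^3$. By the Riesz representation theorem in $L^2(\rho)$, it suffices to prove that for each $w\in C_c^\infty(\X)$,
\begin{equation}\label{dual}
\int\Big(-D\rho\,\Delta w+\frac V2\rho^2w-\frac V2\rho w^2\Big)\le m.
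\end{equation}
Take $M=m+1$ and $b=\hat w$. Let $W_0\subset W_1\subset W$ be windows, each containing the $2N$-neighborhood of the previous one, with $b$ supported in $W_0$. We use the same names for their images in $\X$. Let $\sT$ be the set of blobs that meet $W_0$, are not oversized, and have at least $\eps_0N^4$ points. It is likely that $|\sT|\le C_{\eps_0}s$, and $|b(B)|\le C$ on $\sT$. Let $\sB$ be as in Proposition \ref{prop.hom}, with $\eps<\eps_0$. Let $\sS$ be the set of blobs of $\sB$ contained in $\C^*$. The parameters are chosen in the order $K,\eps_0,\eps,\eta,\theta,\mathcal O$.

\emph{Step 1: small blobs.} Grow $\C^*$, revealing $\omega^\delta$ along the way, and consider $\Sigma_\eps=\sum_{B\subset\C^*}\min(|B\cap W|,\eps N^4)$. By \eqref{classic} and \eqref{HMS}, examining an edge $(u,v)$ adds on average at most
$$C\delta N^2\min\big(\sqrt\eps,\ e^{-c\operatorname{dist}(v,W)/N}\big).$$
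By \eqref{count}, it is likely that $\C^*$ has at most $CN^{d-2}$ points in each cube of side $N$ within distance $N^2$ of $W$. These means then add up to at most $CK\eps^{1/4}N^{d-2}$. The increments are bounded by $\eps N^4$. By the exponential supermartingale with parameter $1/(\eps N^4)$, it is likely that $\Sigma_\eps\le CK\eps^{1/4}N^{d-2}$. We fix $\eps_0$ so that $\Sigma_{\eps_0}\le K^{-2}N^{d-2}$ is likely.

Next, at most $C\Sigma_\eps$ edges are examined from points of $W$ whose blob is not in $\sB$. Each of them finds a blob of $\sT$ with conditional probability at most $C\delta\eps_0^{-1/2}N^{-2}$. These probabilities add up to at most $C_{K,\eps_0}\eps^{1/4}s$. By Chernoff's bound, for $\eps$ small it is likely that at most $s/K$ blobs of $\sT$ have a parent outside $\sB$.

\emph{Step 2: reduction to a ghost field.} Use thresholds for the pairs $(B',B)\in\sB\times\sT$. Except for the blobs just counted and the initial ones, a blob $B\in\sT$ lies in $\C^*$ if and only if $\xi_B\le\kappa(B,\sS)$.

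Let $S$ be the union of the blobs of $\sS$. On our event, the restriction of $\pi_\theta*\rho^S$ to $W_1$ belongs to a compact set of continuous functions. At the price of a constant factor in the probability, we may assume that it is uniformly within $\eta$ of a deterministic function $f^*$, which we extend by $0$. For $\theta$ and $\mathcal O$ small, Step 1 allows us to take
$$0\le f^*\le\pi_\theta*\rho+1,\qquad\|f^*-\rho\|_{L^1(W_1)}\le CK^{-2}.$$
Let $h^*=\hat f^*$. By Proposition \ref{prop.hom}(ii), applied to the blobs with a positive and with a negative error,
$$\sum_{B\in\sT}|\kappa(B,\sS)-h^*(B)|\le C_{K,\eps_0}\eta s.$$
So at most $C_{K,\eps_0}\sqrt\eta s$ terms exceed $\sqrt\eta$. The number of $B\in\sT$ with $|\xi_B-h^*(B)|\le\sqrt\eta$ is dominated by a binomial variable with parameters $|\sT|$ and $2\sqrt\eta$. For $\eta$ small, $\C^*$ and $\K_{h^*}$ thus differ by at most $Cs/K$ blobs of $\sT$, outside an event of probability $e^{-Ms+o(s)}$.

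Now let $f=\min(f^*,K^{2/3})$ and $h=\hat f$. The weak $L^3$ bound gives
$$\|f^*-f\|_1\le CK^{-4/3},\qquad\int f^3\le C\log K,\qquad\|f-\rho\|_{L^2(W_1)}\to0\ \text{ as }K\to\infty.$$
The size of $\K_{h^*}\setminus\K_h$ is dominated by a sum of a Poisson number, with mean $\|h^*-h\|_1$, of copies of $|B(0)|$. As $\bE e^{c\delta^2|B(0)|}\le1+C\delta$, it is likely to be at most $CK^{-4/3}N^{d-2}$. The same domination bounds the volume of the blobs of $\K_{h^*}$ with fewer than $\eps_0N^4$ points, as in Step 1. Oversized blobs were bounded after \eqref{over}. Since $|b|\le CKN^{-4}$, we get $|b(\C^*)-b(\K_h)|\le CK^{-1/3}s$. For $\mathcal O$ small, and arbitrarily large $N$, it follows that
\begin{equation}\label{reduced}
\bP\Big(b(\K_h)\ge\Big(\alpha K\int\rho w-CK^{-1/3}\Big)s\Big)\ge e^{-ms-o(s)}.
\end{equation}

\emph{Step 3: the cost.} Write $o_K(1)$ for a quantity that tends to $0$ when $N\to\infty$ and then $K\to\infty$. We expand the exponential in $\bE\,b(\K_h)=\sum_xb(x)\bE[1-e^{-h(B(x))}]$. By \eqref{mom1} and \eqref{PK}, the linear term is
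$$\langle h,\tau_\delta*b\rangle=s\Big(\alpha K\int fP_Kw+o(1)\Big)=s\Big(\alpha K\int\rho w+D\int\rho\,\Delta w+o_K(1)\Big).$$
For the other terms note that, by Jensen's inequality in each blob, $\sum_x\bE|u(B(x))|^k\le\|u\|_k^k\,\bE|B(0)|^k$ for any function $u$. With $k=3$, the cubic remainder is $O(sK^{-1}\log K)$. With $k=2$, we may replace $f$ in the quadratic term by a Lipschitz function close to $\rho\1_{W_1}$ in $L^2$. By \eqref{mom2} this term is $-s(\frac V2\int\rho^2w+o_K(1))$. Finally $\bar b\le|b|+CK^{2/3}N^{-4}$, so \eqref{mom2} and \eqref{classic} give
$$\sum_xh(x)\,\bE\,\mathcal E\big(\bar b(B(x))\big)\le s\Big(\frac V2\int\rho w^2+o_K(1)\Big).$$
Combine \eqref{reduced} with Lemma \ref{lem.ghost} and Markov's inequality. The terms $\alpha K\int\rho w$ cancel, and $K\to\infty$ gives \eqref{dual}. \qed

\subsection{Proof of Proposition \ref{prop.lower}}
\emph{Step 1: a strict subsolution.} We may assume $\rho\ne0$ and $-D\Delta\rho+\frac V2\rho^2=Vw_*\rho$ with $w_*\in L^2(\rho)$. Let $\phi$ be a narrow Gaussian density, and $\rho_0=\rho*\phi$. This function is smooth, positive, and vanishes at infinity. By Jensen's inequality,
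$$-D\Delta\rho_0+\tfrac V2\rho_0^2\le V(w_*\rho)*\phi,\qquad\big((w_*\rho)*\phi\big)^2\le\rho_0\cdot(w_*^2\rho)*\phi.$$
Let $\zeta>0$ be a small regular value of $\rho_0$, and $\Sigma=\{\rho_0\ge\zeta\}$. Set $\rho_1=\Psi(\rho_0)$, with $\Psi(y)=(\sqrt y-\sqrt\zeta)_+^2$. The function $\Psi$ is convex, $\Psi'\le1$, and $\Psi(y)=y\Psi'(y)^2$. Hence
$$-D\Delta\rho_1+\tfrac V2\rho_1^2\le V\Psi'(\rho_0)\,(w_*\rho)*\phi,\qquad\frac1{2V}\int_\Sigma\frac{(-D\Delta\rho_1+\frac V2\rho_1^2)_+^2}{\rho_1}\le I(\rho).$$
The function $\Delta\rho_1$ vanishes outside $\Sigma$, is continuous on $\Sigma$, and equals $|\nabla\rho_0|^2/(2\zeta)>0$ on $\partial\Sigma$. So for any $\eta_0>0$ there is a Lipschitz $w\ge0$ with compact support such that
\begin{equation}\label{subsol}
D\Delta\rho_1+Vw\rho_1-\tfrac V2\rho_1^2>0\ \text{ on }\Sigma,\qquad\frac V2\int\rho_1w^2\le I(\rho)+\eta_0.
\end{equation}
We can arrange that $\rho_1$ is in the interior of $\mathcal O$. It is then enough to obtain $\rho^\C(\psi_i)\ge\rho_1(\psi_i)-\eta_1$, for a given $\eta_1>0$ and finitely many $\psi_i\ge0$ in $C_c(\R^d)$. Indeed, if the $\psi_i$ form a fine partition of unity near $\Sigma$ and $\eta_1$ is small, a measure of the form $\sum_ic_i\psi_i\rho^\C$, with $0\le c_i\le1$, is in $\mathcal O$.

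\emph{Step 2: a change of measure.} Let $h=\hat\rho_1$ and $b=\hat w$. Let $\sT$ be the set of blobs that are not oversized and have $h(B)\ge\eps$. They lie in a fixed window, and have at least $c\eps N^4/K$ points. Under a new law $\bP^*$, let the threshold of each $B\in\sT$ have hazard rate $1+b(B)$ on $[0,h(B)]$, and $1$ afterwards. By \eqref{mom2}, the relative entropy of $\bP^*$ is at most
\begin{equation}\label{entropy}
\frac12\,\bE\sum_Bh(B)b(B)^2\le(I(\rho)+2\eta_0)s,
\end{equation}
for $K$ large. For $u\in(0,1]$, let $\sS_u=\{B\in\sT:\xi_B\le uh(B)\}$. By \eqref{PK}--\eqref{mom2} and \eqref{classic},
$$N^2\,\bE\big[1-e^{-(1+b(B(x)))h(B(x))}\big]=\Big(\rho_1+\frac{DP_K\Delta\rho_1+Vw\rho_1-\frac V2\rho_1^2}{\alpha K}\Big)(\bar x)+O(K^{-3/2})+o(1).$$
On $\Sigma$ one has $P_K\Delta\rho_1=(P_K\1_\Sigma)\Delta\rho_1+o_K(1)$. Here $P_K\1_\Sigma$ is at least $1/3$, and tends to $1$ away from $\partial\Sigma$. By \eqref{subsol}, and since $\rho_1=0<\Delta\rho_1$ on $\partial\Sigma$, the right side is at least $\rho_1+c/K$ on $\Sigma$. By \eqref{over} and \eqref{classic}, this remains true if we restrict to $B(x)\in\sT$, for $K$ large and then $\eps$ small. We fix $K$ and $\eps$, and constants may now depend on them. By concavity in $u$, there is $c_1\in(0,1)$ such that
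$$N^2\,\bP^*(B(x)\in\sS_u)\ge(1+3c_1)\,u\,\rho_1(\bar x).$$

The profiles of $\sS_u$ and $\sT$ concentrate around their means. Indeed, if $F$ is increasing with values in $[0,1]$, the covariance of $F(B(x))$ and $F(B(y))$ is at most $\tau_\delta(x-y)$. So sums over the window with bounded nonnegative weights have variance $O(N^{d+2})=o(N^{2d-4})$. The conditional probability that $B(x)\in\sS_u$ given $\omega^\delta$ is a difference of two such functions, and the thresholds add a variance $O(N^{d+2})$.

Fix a small $u_0$, and let $u_{i+1}=\min(1,(1+c_1)u_i)$. By Proposition \ref{prop.hom}(ii), for any $\eta>0$ the following holds with $\bP^*$-probability tending to one. The profile of $\sS_1$ gives mass at least $\rho_1(\psi_i)-\eta_1/2$ to each $\psi_i$, one has $|\sS_{u_0}|\le Cu_0s$, and for all $\sD\subset\sT$ and all $u$ in our sequence,
\begin{equation}\label{expand}
\kappa(\sD,\sS_u)\ge(1+3c_1)u\sum_{B\in\sD}h(B)-\eta s,\qquad\kappa(\sD,\sT)\le C|\sD|+\eta s.
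\end{equation}
We include in this event the conclusion of Proposition \ref{prop.hom}(ii). By \eqref{entropy} and the entropy inequality, it has probability at least $\exp(-(I(\rho)+3\eta_0)s)$ under $\bP$. We condition on $\omega^\delta$ and the thresholds, in this event.

\emph{Step 3: a seed.} Split the sprinkling into two independent parts, with rates $(1-c_2)\kappa$ and $c_2\kappa$, where $(1-c_2)(1+3c_1)=1+2c_1$. The thresholds represent the first part. Run the second part among the blobs of $\sS_{u_0}$, in continuous time up to time one. Let $\sD$ be the union of the components $\sD^i$ that have fewer than $s/\log N$ blobs. Apply Proposition \ref{prop.hom}(ii) to the combination of the $\sD^i$ with independent random signs, and average. This gives $\sum_i\kappa(\sD^i,\sD^i)\le4\eta s+o(s)$.

Set $\beta=\exp(-\log^3(1/u_0))$, and take $\eta\le\eps u_0\beta/20$. By \eqref{expand}, as long as $|\sD|>\beta s$, components merge at a rate at least $cu_0\beta s$. There can be at most $Cu_0s$ mergers. By comparison with a Poisson process, we reach $|\sD|\le\beta s$ with probability at least $\exp(-Cu_0\log(1/\beta)s)$. This is more than $e^{-\eta_0s}$ for $u_0$ small. On this event, choose a set $Y$ with one point in each of the $O(\log N)$ other components.

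\emph{Step 4: growth.} Run the threshold dynamics starting from these components. Let $\sD_u$ be the set of blobs of $\sS_u$ that are never found, so that $|\sD_{u_0}|\le\beta s$. If $u<u'$ are consecutive terms of our sequence, each $B\in\sD_{u'}$ satisfies
$$(1-c_2)\kappa(B,\sS_u\setminus\sD_u)<\xi_B\le(1+c_1)uh(B).$$
Summing over $B$ and using \eqref{expand}, we get $c_1u\eps|\sD_{u'}|\le C|\sD_u|+2\eta s$. After $O(\log(1/u_0))$ steps this yields $|\sD_1|\le\exp(C\log^2(1/u_0))\beta s$. For $u_0$ small, the blobs found thus have a profile giving mass at least $\rho_1(\psi_i)-\eta_1$ to each $\psi_i$.

There are $e^{o(s)}$ possible sets $Y$. So for some deterministic $Y$, the dynamics started from the components of $Y$ has this property with probability at least $\exp(-(I(\rho)+5\eta_0)s)$. For fixed $Y$, the blobs found are stochastically dominated by $\bigcup_{y\in Y}\C(y)$. The event is increasing, and by FKG it costs only a factor $N^{-C|Y|}$ to connect $Y$ to the origin. As $\eta_0$ is arbitrary, the proof is complete. \qed

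\section{Proof of Theorems \ref{theo.main}, \ref{theo.scenario} and \ref{theo.profile}}\label{sec.theo}
Theorem \ref{theo.profile} follows at once from Propositions \ref{prop.upper} and \ref{prop.lower}. From now on $t=N^{d-4}$, so that $s=t^\gamma$.

The change $\rho\mapsto\lambda^{-2}\rho(\cdot/\lambda)$ multiplies $I(\rho)$ by $\lambda^{d-6}$ and $\int\rho^2$ by $\lambda^{d-4}$. So the infimum defining $\mathcal I_\infty$ may be taken over $\int\rho^2>1$, and for any two profiles on $\R^d$,
\begin{equation}\label{scaling}
I(\rho)+I(\tilde\rho)\ge\frac{\mathcal I_\infty}2\big(\|\rho\|_2^{2\gamma}+\|\tilde\rho\|_2^{2\gamma}\big)\ge\mathcal I_\infty\big(\|\rho\|_2\|\tilde\rho\|_2\big)^\gamma.
\end{equation}
Taking $\rho=f^4$ with $f\in C_c^\infty$ shows that $\mathcal I_\infty<\infty$.

\begin{proof}[Proof of the lower bound in Theorem \ref{theo.main}]
Let $\int\rho^2>1$. There are $\eta>0$ and a probability density $\phi\in C_c(\R^d)$ with $\iint\phi(x-y)\rho(x)\rho(y)\,dx\,dy>1+\eta$. This is an open and increasing condition on a pair of measures. By Proposition \ref{prop.lower}, with probability at least $\exp(-2I(\rho)s-o(s))$,
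$$\sum_x\phi^N(x)\,|\C\cap(\tilde\C+x)|>(1+\eta)t.$$
So for some deterministic $x$ with $|x|\le CN$, the event $|\C\cap\tilde\C(x)|>t$ obeys the same lower bound. By FKG we can connect $x$ to $0$ in $\tilde\omega$ at a polynomial cost. This proves the lower bound. With Proposition \ref{prop.loc}, it shows that $\mathcal I_\infty>0$.
\end{proof}

The upper bound and Theorem \ref{theo.scenario} rest on the following lemma.

\begin{lemma}\label{lem.windows}
Let $z_1,\dots,z_J$ be centers as in Section \ref{sec.plan}, and let $L,t_1,\dots,t_J>0$. Then
$$\bP\big(|\C(z_j)\cap\tilde\C(z_j)\cap Q(z_j,LN)|\ge t_jt\ \text{ for all }j\big)\le\exp\Big(-\mathcal I_\infty\sum_jt_j^\gamma\,s+o(s)\Big).$$
\end{lemma}
\begin{proof}
On this event all the clusters involved have more than $N^4$ points in the window. Apply Proposition \ref{prop.hom}(i) with $K=0$, $M$ large, and $U=\tilde\C(z_j)\cap Q(z_j,LN)$. Let $0\le\psi\le1$ be in $C_c(\R^d)$ and equal to $1$ on $Q(0,L)$. Outside a negligible event, the profiles $(\rho^j)$ of $\C^*$ and $(\tilde\rho^j)$ of $\tilde\C^*$ satisfy $\int\pi_\theta*(\psi\tilde\rho^j)\,d\rho^j\ge t_j-\eta$ for all $j$. This condition is closed, and it implies $\|\rho^j\|_2\|\tilde\rho^j\|_2\ge t_j-\eta$. The two profiles are independent, so Proposition \ref{prop.upper} gives the large deviation upper bound for the pair. We conclude with \eqref{scaling}, letting $\eta\to0$.
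\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{theo.main}, and of Theorem \ref{theo.scenario}]
Let $E\subset\{|\J|>t\}$ be an event with $\bP(E)\ge e^{-ms}$ along a sequence of values of $N$. Fix $\eta>0$ and $M=m+1$, and tile $\Z^d$ by cubes of side $N$. By Proposition \ref{prop.loc}, on most of $E$ a bounded number of tiles contain together at least $(1-\eta)t$ points of $\J$. At a polynomial cost we fix their number $k$, and the number $n_i\ge1$ of points of $\J$ in the $i$-th one. Pick a point $y_i$ of $\J$ in this tile.

We need to sum over $y=(y_1,\dots,y_k)$ without losing the constant. Let $y_0=0$, $\ell=\exp(\log^3N)$ and $\Omega=\bigcup_{i=0}^kQ(y_i,\ell)$. Let $E_y$ be the following increasing event on the edges of $\Omega$: each of the two configurations restricted to $\Omega$ has a union of at most $s/\log^2N$ clusters, and these two unions share at least $n_i$ points in the tile of $y_i$, for each $i$.

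A cluster of the restriction to $\Omega$ which is part of $\C$ and meets one of the tiles either contains $0$, or has at least $c\ell$ points. By BK and \eqref{classic}, the probability that more than $s/\log^2N-1$ clusters of that size meet the tiles is at most $e^{-cs\log N}$. Let $p_y$ be the probability that $y_0,\dots,y_k$ are connected when all the edges of $\Omega$ are declared open. By independence,
$$e^{-ms-o(s)}\le\sum_yp_y^2\,\big(\bP(E_y)+2e^{-cs\log N}\big),$$
where $y$ runs over the values that can occur on $E$. The event defining $p_y$ is realized by at most $k$ open paths with endpoints in $\Omega$. Fix these endpoints. By FKG, connect each of them to the center of its cube, and connect the centers of touching cubes. This gives $p_y\le\ell^C\,\bP(y_1,\dots,y_k\in\C)$. Therefore $\sum_yp_y^2\le\ell^C\bE|\J|^k=e^{o(s)}$, and some $y$ satisfies $\bP(E_y)\ge e^{-ms-o(s)}$.

Along a subsequence, each $|y_i-y_{i'}|/N$ converges in $[0,\infty]$. The tiles then form groups of diameter $O(N)$, around centers $z_1,\dots,z_J$ as in Section \ref{sec.plan}. We may also assume that the sum of the $n_i/t$ over the $j$-th group, truncated at $1$, converges to some $t_j$. Then $\sum_jt_j\ge1-\eta$. On $E_y$, choose a point in each nonempty intersection of a tile with one of the selected clusters. There are $O(s/\log^2N)$ such points, and so $e^{o(s)}$ choices. By FKG, it costs a factor $e^{-o(s)}$ to connect them to the center of their group, in their own configuration. Lemma \ref{lem.windows}, applied to the groups with $t_j>0$, now gives
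\begin{equation}\label{final}
m\ge\mathcal I_\infty\sum_jt_j^\gamma.
\end{equation}

Take $E=\{|\J|>t\}$. Since $\sum_jt_j^\gamma\ge1-\eta$, and $\eta$ is arbitrary, we get $m\ge\mathcal I_\infty$. This proves Theorem \ref{theo.main}.

Suppose that Theorem \ref{theo.scenario} fails for some $\eps\in(0,1)$. Then there is a sequence of values of $N$, and $L_N\to\infty$, for which the following event $E$ has conditional probability at least $e^{-o(s)}$: $|\J|>t$, and no cube of side $L_NN$ contains more than $(1-\eps)t$ points of $\J$. By Theorem \ref{theo.main}, any $m>\mathcal I_\infty$ is admissible for $E$. All the $t_j$ are now at most $1-\eps$, so \eqref{final} gives $1\ge(1-\eta)(1-\eps)^{\gamma-1}$. As $\gamma<1$, this is false for $\eta$ small.
\end{proof}

\end{document}
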